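\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\EM}{\operatorname{EM}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\bb}{\bar{b}}
\newcommand{\M}{\mathfrak{M}}

\title[Categoricity in classes with intersections]{Shelah's categoricity conjecture in universal classes and in classes with intersections}
\author{Claude}
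\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Working in ZFC, we show:

\begin{thm}\label{thm-univ}
Let $K$ be a universal class with arbitrarily large models, and put $H_1 := \beth_{(2^{\LS(K)})^+}$. If $K$ is categorical in some $\mu > \LS(K)$, then $K$ is categorical in every $\nu \ge \min(\mu, H_1)$. For the models of a universal $L_{\omega_1,\omega}$ sentence, $H_1$ can be replaced by $\beth_{\omega_1}$.
\end{thm}

These are the thresholds conjectured by Shelah, and neither can be lowered. The proof adapts a commutator argument of Bays, Hart, Hyttinen, Kes\"al\"a and Kirby. It needs only a closure operator, so it applies to abstract elementary classes (AECs) that are not assumed to be tame or to have amalgamation:

\begin{thm}\label{thm-inter}
Let $K$ be an AEC with arbitrarily large models which admits intersections, or just locally admits intersections. If $K$ is categorical in some $\mu > \LS(K)$, then $K$ is categorical in every $\nu \ge \min(\mu, H_1)$. Moreover $K$ is tame and $K_{\ge \min(\mu, H_1)}$ has amalgamation.
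\end{thm}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By Morley's theorem \cite{Mor65a}, categoricity of a countable first-order theory does not depend on the uncountable cardinal in which it is tested. Outside first-order logic, a class may contain stray models whose sizes are bounded but reach almost to the Hanf number. Shelah conjectured that above this number Morley's theorem holds again. For an AEC $K$, we write $H_1 := \beth_{(2^{\LS(K)})^+}$.

\begin{conjecture}[Shelah; see the introduction of \cite{Vas17a}]\label{conj} \
\begin{enumerate}
\item\label{conj-1} An $L_{\omega_1,\omega}$ sentence in a countable vocabulary that is categorical in one cardinal $\ge \beth_{\omega_1}$ is categorical in all of them.
\item\label{conj-2} An AEC that is categorical in one cardinal $\ge H_1$ is categorical in all of them.
\end{enumerate}
\end{conjecture}

The \emph{eventual} categoricity conjecture asks only for some threshold depending on $\LS(K)$. Shelah and Vasey \cite{SV24} derived it from a proper class of strongly compact cardinals. A recent preprint of OpenAI \cite{OAI26a} gives a proof in ZFC, with no bound on the threshold. Its companion \cite{OAI26b} shows that Conjecture \ref{conj}(\ref{conj-2}) fails under the continuum hypothesis\footnote{Conjecture \ref{conj}(\ref{conj-2}) had been claimed for all AECs in \cite{Esp23}; the example of \cite{OAI26b} contradicts that claim. None of these three preprints is used in our proofs.}. It thus remains to find the classes for which the conjectured thresholds are correct.

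Universal classes, the classes of structures closed under isomorphisms, substructures and unions of chains, have been the main test case. The closest earlier results are the following.

\begin{itemize}
\item Vasey \cite{Vas17a} proved that a universal class categorical in cardinals of arbitrarily high cofinality is categorical on a tail. In \cite[Theorem 7.3]{Vas17b} he started from a single cardinal and obtained the threshold $\beth_{H_1}$, or $\beth_{\beth_{\omega_1}}$ for a universal $L_{\omega_1,\omega}$ sentence. He reached $H_1$ under the extra assumption of amalgamation \cite{Vas17c}.
\item Hyttinen and Kangas \cite{HK18} start from a universal class with arbitrarily large models that is categorical in a \emph{regular} $\mu > \LS(K)^+$. They obtain categoricity from $\min(\mu, \beth_{(2^{\LS(K)^+})^+})$ on, together with a description of the models.
\item Ackerman, Boney and Vasey \cite{ABV19} extended the transfer at $\beth_{H_1}$ to multiuniversal classes. More generally, they treat AECs with intersections whose Galois types are quantifier-free types and satisfy a finitary isolation condition.
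\end{itemize}

Theorem \ref{thm-univ} proves both parts of Conjecture \ref{conj} for universal classes, since a model at the threshold already yields arbitrarily large models. It also allows any starting cardinal above $\LS(K)$, as Morley's theorem does.

The three results above rely on the fact that, in the classes they treat, Galois types are determined by their finite restrictions. This fails for general AECs with intersections, which need not be tame \cite{BS08}. Theorem \ref{thm-inter} proves Conjecture \ref{conj}(\ref{conj-2}) for all of these classes, and Theorem \ref{countable} gives the matching case of Conjecture \ref{conj}(\ref{conj-1}). Tameness becomes a conclusion. This settles a problem raised in \cite[Section 3]{Vas17a}: for AECs with intersections, the conjecture of Grossberg and VanDieren \cite[Conjecture 1.5]{GV06} that categoricity implies tameness is true. We do not settle Conjecture \ref{conj}(\ref{conj-1}) for arbitrary sentences.

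The main tool is a gluing theorem (Theorem \ref{gluing}) which needs no categoricity. Call a set \emph{symmetric} if any two of its elements can be exchanged over the closure of countably many others. We show that the closure of a symmetric set is determined by its size and by the closure of one countably infinite subset. The commutator in Lemma \ref{commutator} is the one with which Bays, Hart, Hyttinen, Kes\"al\"a and Kirby \cite{BHHKK14} proved that quasiminimal structures are excellent. What we add is that it works without quasiminimality, countable closures or homogeneity, provided one restricts to isomorphisms that extend to infinitely many further generators. It can therefore be used \emph{before} any stability theory has been developed.

The rest of the proof follows the plan of Baldwin and Lachlan \cite{BL71}: find a minimal type and show that its realizations generate every large model. As in \cite{HK18}, we exploit that the closure of a long indiscernible sequence is itself a model in the categoricity cardinal.

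Section \ref{sec-prelim} collects the background, and Section \ref{sec-sym} proves the gluing theorem. Section \ref{sec-sat} shows that the model in the categoricity cardinal is saturated relative to its extensions. Section \ref{sec-min} builds minimal types and bases. Section \ref{sec-transfer} proves the theorems of the abstract. Appendix \ref{sec-app} shows that the thresholds are optimal and explains why the Hart--Shelah example is not covered.

The reader needs only the basics of AECs and of Ehrenfeucht--Mostowski models, as in \cite{Bal09}. No earlier categoricity transfer is used.

\section{AECs which locally admit intersections}\label{sec-prelim}

We write $\le$ for the ordering of an AEC $K$, and \emph{model}, \emph{submodel} and \emph{embedding} are meant in the sense of $K$. The empty structure is allowed. Juxtaposition denotes union or concatenation, countable sets may be finite, and a map is \emph{over $A$} if it fixes $A$ pointwise.

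\begin{defin}[\cite{BS08}, {\cite[Section 2]{Vas17a}}]
For $S \subseteq N \in K$, let $\cl^N(S) := \bigcap\{M \le N \mid S \subseteq M\}$. The AEC $K$ \emph{admits intersections} if $\cl^N(S) \le N$ for all such $S$ and $N$. It \emph{locally admits intersections} if this holds whenever $S$ contains a submodel of $N$.
\end{defin}

A universal class, ordered by inclusion, admits intersections: $\cl^N(S)$ is the substructure generated by $S$.

\begin{hypothesis}
$K$ is an AEC which locally admits intersections, and $\lambda := \LS(K)$. A set or model is \emph{small} if it has size at most $\lambda$.
\end{hypothesis}

We use the following properties without mention.

\begin{fact}[{\cite[Section 2]{Vas17a}}]
Let $A \le N$ and $S \subseteq N$.
\begin{enumerate}
\item If $f : N \to N'$ is an embedding, then $f[\cl^N(AS)] = \cl^{N'}(f[AS])$. We therefore usually drop the superscript.
\item $\cl(AS)$ is the union of the models $\cl(AS_0)$ for $S_0 \subseteq S$ finite. It has size at most $|AS| + \lambda$.
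\item Let also $A \le N'$. Sequences $\bb$ from $N$ and $\bb'$ from $N'$ have the same Galois type over $A$ if and only if some isomorphism $\cl^N(A\bb) \cong \cl^{N'}(A\bb')$ over $A$ sends $\bb$ to $\bb'$. We then write $\bb \equiv_A \bb'$.
\end{enumerate}
\end{fact}

From now on, \emph{type} means Galois type.

A \emph{blueprint} assigns to each linear order $I$ a structure $\EM(I)$ generated by $I$, in a fixed vocabulary of size $\lambda$ which extends that of $K$ and has a constant symbol. We require that order embeddings extend to embeddings of these structures, that the reduct of $\EM(I)$ be in $K$, and that the reduct of every substructure be a submodel of it. For $J \subseteq I$ we identify $\EM(J)$ with the substructure generated by $J$. Closures and types always refer to the reducts.

\begin{fact}[Shelah's presentation theorem and Morley's method \cite{Mor65b}; see {\cite[Chapters 4, 8 and Appendix A]{Bal09}}]\label{morley}
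Every nonempty model has an expansion, called a \emph{Skolemization}, to a fixed vocabulary of size $\lambda$ with a constant symbol, such that:
\begin{enumerate}
\item The reduct of every substructure of a Skolemization is a submodel.
\item For $\beta < (2^\lambda)^+$, let $N_\beta$ be an expansion of a Skolemization, all in one vocabulary of size $\lambda$. Let $P_\beta \subseteq N_\beta$ be a linearly ordered set of size at least $\beth_\beta$. Then there is a blueprint in this vocabulary such that, for every finite $I$, $\EM(I)$ is isomorphic to a substructure of some $N_\beta$ by a map sending $I$ increasingly into $P_\beta$.
\end{enumerate}
In particular, a blueprint exists if $K$ has arbitrarily large models.
\end{fact}

\section{Symmetric sets are determined by their countable parts}\label{sec-sym}

Categoricity is not assumed in this section. When a model $A \le N$ and a set $X \subseteq N$ are understood, we write $[S] := \cl(AS)$ for $S \subseteq X$.

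\begin{defin}
An infinite set $X \subseteq N$ is \emph{symmetric over $A$} if $xy \equiv_{[S]} yx$ for all countable $S \subseteq X$ and all distinct $x, y \in X \setminus S$. An automorphism of $[Sxy]$ witnessing this is a \emph{transposition} of $x$ and $y$.
\end{defin}

Symmetry depends only on the types of the countably infinite subsets of $X$. It is preserved when $A$ is replaced by a submodel.

\begin{lem}\label{countable-perm}
Let $X$ be symmetric over $A$. Let $\sigma : Y \to Y'$ be a bijection between countable subsets of $X$ which is the identity on $U \subseteq Y$. Then $\sigma$ extends to an isomorphism $[Y] \cong [Y']$ over $[U]$.
\end{lem}
\begin{proof}
List $Y \setminus U$ as $y_0, y_1, \ldots$. We build automorphisms $g_n$ of $[YY']$ that permute $YY'$ and agree with $\sigma$ on $Uy_{<n}$. Let $g_0$ be the identity. Let $g_{n+1} := \pi g_n$, where $\pi$ is a transposition of $g_n(y_n)$ and $\sigma(y_n)$ on $[YY']$, or the identity if these elements are equal. Neither element is in $\sigma[Uy_{<n}]$, so $g_{n+1}$ agrees with $g_n$ on $[Uy_{<n}]$. The union of the maps $g_n \rest [Uy_{<n}]$ is as required.
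\end{proof}

Thus all injective $\omega$-sequences from $X$ have the same type over $A$.

\begin{defin}
Sets $X \subseteq N$ and $X' \subseteq N'$, both symmetric over $A$, are \emph{similar} if their injective $\omega$-sequences have the same type over $A$.

Given a bijection $\sigma : X \to X'$ and $S \subseteq X$, an \emph{$S$-map} is an isomorphism $\cl^N(AS) \cong \cl^{N'}(A\sigma[S])$ over $A$ which extends $\sigma \rest S$. An \emph{$S$-automorphism} is an automorphism of $[S]$ which fixes $AS$ pointwise.
\end{defin}

An $S$-map restricts to a $T$-map for every $T \subseteq S$. In particular, an $S$-automorphism maps each $[T]$ onto itself.

\begin{thm}[Gluing]\label{gluing}
Let $X$ and $X'$ be similar symmetric sets over $A$, and let $\sigma : X \to X'$ be a bijection. Then there is an $X$-map.

Moreover, let $Y \subseteq X$ be infinite and let $\seq{X_j : j \in J}$ be pairwise disjoint, possibly empty, subsets of $X \setminus Y$. For each $j$ let $f_j$ be a $YX_j$-map, and suppose that the $f_j$ agree on $[Y]$. Then some $X$-map extends all the $f_j$.
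\end{thm}

Fix $X$, $X'$ and $\sigma$ for the proof. For a finite $u \subseteq X$, call a $u$-map or $u$-automorphism \emph{stable} if it extends to a $Y$-map or $Y$-automorphism for some countably infinite $Y \supseteq u$.

A stable $u$-map extends in this way to \emph{every} countably infinite $Y_1 \supseteq u$. Indeed, take a bijection $Y_1 \to Y$ fixing $u$. By Lemma \ref{countable-perm}, extend it and its copy in $X'$ to isomorphisms over the closures of $Au$ and $A\sigma[u]$, and transport the $Y$-map along these. The same applies to automorphisms. Consequently the stable $u$-automorphisms form a group $G(u)$, and restriction $G(w) \to G(u)$ is onto for finite $w \supseteq u$. Also, if $f$ is a stable $u$-map, then the stable $u$-maps are exactly the $fg$ with $g \in G(u)$.

For $s \subseteq u$, say that $g \in G(u)$ is \emph{$s$-trivial} if it is the identity on $[u \setminus \{x\}]$ for every $x \in s$.

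\begin{lem}\label{commutator}
Let $s \subseteq u \subseteq v$ be finite subsets of $X$ with $|v \setminus u| \ge |s|$, and let $g \in G(v)$ be $s$-trivial. For every finite $w$ with $u \subseteq w \subseteq X$, some $s$-trivial $h \in G(w)$ agrees with $g$ on $[u]$.
\end{lem}
\begin{proof}
By induction on $|s|$. For $s = \emptyset$, use that $G(w) \to G(u)$ is onto. Otherwise fix $x \in s$ and $z \in v \setminus u$, and let $s_0 := s \setminus \{x\}$.

Assume first that $z \notin w$. Apply the induction hypothesis to $s_0 \subseteq uz \subseteq v$ and $wz$. It gives an $s_0$-trivial $k \in G(wz)$ which agrees with $g$ on $[uz]$. Extend $k$ to a $Y$-automorphism for a countably infinite $Y \supseteq wz$, and let $\pi$ be a transposition of $x$ and $z$ on $[Y]$. Put
$$
h := k \pi^{-1} k^{-1} \pi.
$$
This is a $Y$-automorphism, so it restricts to a member of $G(w)$. We check the requirements.
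\begin{itemize}
\item $\pi$ maps $[u]$ onto $[uz \setminus \{x\}]$. There $k$ agrees with $g$, and $g$ is the identity because $x \in s$. So $h = k = g$ on $[u]$.
\item $\pi$ is the identity on $[w \setminus \{x\}]$, and $k$ maps this model onto itself. So $h$ is the identity on it.
\item For $y \in s_0$, $k$ is the identity on $[wz \setminus \{y\}]$, and $\pi$ maps this model onto itself. So $h$ is the identity on it.
\end{itemize}

If $z \in w$, pick $z' \in X \setminus w$ and apply the first case to $wz' \setminus \{z\}$. Then conjugate by a transposition of $z$ and $z'$ on $[Y]$, for a countably infinite $Y \supseteq wz'$. This transposition fixes $[u]$ pointwise, so the conjugate is as required.
\end{proof}

\begin{lem}\label{filling}
Let $S \subseteq X$ be countably infinite and let $s \subseteq S$ be finite. For $x \in s$ let $f_x$ be an $(S \setminus \{x\})$-map, and suppose that $f_x$ and $f_y$ agree on $[S \setminus \{x,y\}]$ for all $x, y \in s$. Then some $S$-map extends all the $f_x$.
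\end{lem}
\begin{proof}
By induction on $|s|$. The case $s = \emptyset$ holds by similarity, so let $s \neq \emptyset$. For a finite $u$ with $s \subseteq u \subseteq S$, a \emph{solution on $u$} is a stable $u$-map which agrees with $f_x$ on $[u \setminus \{x\}]$ for each $x \in s$.

\underline{Claim 1.} There is a solution on every such $u$.

Fix $x \in s$ and let $s_0 := s \setminus \{x\}$. By induction, there is an $S$-map $f$ extending $f_y$ for all $y \in s_0$. Then $g := f^{-1} f_x$ is an $(S \setminus \{x\})$-automorphism which is the identity on $[S \setminus \{x,y\}]$ for $y \in s_0$. Restrict $g$ to a large enough finite subset of $S \setminus \{x\}$ and apply Lemma \ref{commutator}, with $s_0$, $u \setminus \{x\}$, $u$ in the roles of $s$, $u$, $w$. We get an $s_0$-trivial $h \in G(u)$ which agrees with $g$ on $[u \setminus \{x\}]$. Now $fh$ is a solution on $u$.

\underline{Claim 2.} Let $s \subseteq u \subseteq v \subseteq w$ be finite subsets of $S$ with $|v \setminus u| \ge |s|$. Every solution $f$ on $v$ agrees on $[u]$ with a solution on $w$.

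Let $f'$ be any solution on $w$. Then $(f')^{-1} f \in G(v)$ is $s$-trivial. Lemma \ref{commutator} gives an $s$-trivial $h \in G(w)$ agreeing with it on $[u]$, and $f'h$ is the desired solution.

Write $S$ as the union of finite sets $s \subseteq u_0 \subseteq u_1 \subseteq \cdots$ with $|u_{n+1} \setminus u_n| \ge |s|$. The claims give solutions $g_n$ on $u_{n+1}$ such that $g_{n+1}$ agrees with $g_n$ on $[u_n]$. The union of the maps $g_n \rest [u_n]$ is an $S$-map extending each $f_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluing}]
By similarity there is a $Y$-map for every countably infinite $Y$, so it suffices to prove the second part. Fix a countably infinite $Z \subseteq Y$. By induction on $|s|$, we choose a $Zs$-map $g_s$ for each finite $s \subseteq X \setminus Z$, so that $g_t \subseteq g_s$ when $t \subseteq s$.

If $s \subseteq YX_j$ for some $j$, let $g_s := f_j \rest [Zs]$. This does not depend on $j$, since two such indices exist only if $s \subseteq Y$. Otherwise obtain $g_s$ by applying Lemma \ref{filling} to the maps $g_{s \setminus \{x\}}$, $x \in s$. The union of the $g_s$ is the required $X$-map.
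\end{proof}

We record four consequences. In each of them, $X$ is symmetric over $A$.

\begin{cor}\label{perm}
A permutation of $X$ which is the identity on $U \subseteq X$ extends to an automorphism of $[X]$ over $[U]$. In particular, if $X \setminus U$ is infinite then it is symmetric over $[U]$.
\end{cor}
\begin{proof}
If $U$ is infinite, extend the identity of $[U]$ by Theorem \ref{gluing}. If $U$ is finite, first apply Lemma \ref{countable-perm} to a countably infinite set containing $U$, and then extend.
\end{proof}

\begin{cor}\label{meet}
Let $Z \subseteq Z' \subseteq X$ with $Z$ infinite, let $[Z] \le B \le [Z']$, and let $W \subseteq X \setminus Z'$. Then $\cl(BW) \cap [Z'] = B$.
\end{cor}
\begin{proof}
Let $d$ be in the intersection. Choose finite sets $B_0 \subseteq B$, $w \subseteq W$ and $u \subseteq Z'$ with $d \in \cl(AB_0w)$ and $B_0 d \subseteq [u]$. By Corollary \ref{perm}, some automorphism over $[u]$ sends $w$ into $Z$. It fixes $d$, so $d \in \cl(AB_0Z) \subseteq B$.
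\end{proof}

Let $Y \subseteq X$ be infinite, let $w$ and $w'$ be injective finite tuples of equal length from $X \setminus Y$, and let $c \in [Yw]$. A \emph{copy of $c$ on $w'$} (over $Y$) is an element $c' \in [Yw']$ with $w'c' \equiv_{[Y]} wc$. Copies exist by Corollary \ref{perm}.

\begin{cor}\label{copies}
In this situation, assume that $c \notin [Y]$. Let $\seq{w_\alpha : \alpha \in I}$ be an infinite family of pairwise disjoint such tuples, and let $c_\alpha$ be a copy of $c$ on $w_\alpha$.
\begin{enumerate}
\item $c_\alpha \notin [Y \cup \bigcup_{\beta \neq \alpha} w_\beta]$. In particular, the $c_\alpha$ are distinct.
\item $C := \{c_\alpha \mid \alpha \in I\}$ is symmetric over $[Y]$, and every permutation of $C$ extends to an automorphism of $[X]$ over $[Y]$.
\end{enumerate}
\end{cor}
\begin{proof}
The first part is Corollary \ref{meet} with $B = [Y]$. For the second, let $\rho$ be a permutation of $I$. For each $\alpha$ moved by $\rho$, take an isomorphism over $[Y]$ sending $w_\alpha c_\alpha$ to $w_{\rho(\alpha)} c_{\rho(\alpha)}$. By Theorem \ref{gluing}, these maps and the identity of $[Y \cup \bigcup_{\rho(\alpha) = \alpha} w_\alpha]$ extend to a single automorphism of $[X]$. The permutations that exchange two indices witness symmetry.
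\end{proof}

\begin{cor}[Stationarity]\label{stationary}
Let $Z \subseteq Z' \subseteq X$ with $Z$ infinite, and let $\bb, \bb'$ be finite tuples from $[Z \cup (X \setminus Z')]$. Every isomorphism $f$ witnessing $\bb \equiv_{[Z]} \bb'$ extends to one witnessing $\bb \equiv_{[Z']} \bb'$.
\end{cor}
\begin{proof}
Choose finite $u \subseteq Z$ and $v \subseteq X \setminus Z'$ with $\bb, \bb'$ in $[uv]$. Then $f$ maps $B := \cl([u]\bb)$ onto $B' := \cl([u]\bb')$. The set $Z' \setminus u$ is symmetric over $[uv]$, hence over $B$ and over $B'$. If we identify $B$ with $B'$ through $f$, we have two symmetric sets over one model, and $f$ is a $(Z \setminus u)$-map between them. In particular they are similar. By Theorem \ref{gluing}, $f$ extends to an isomorphism $g : \cl([Z']\bb) \cong \cl([Z']\bb')$ which fixes $Z'$ pointwise.

The restriction of $g$ to $[Z']$ is a $Z'$-automorphism over $[Z]$. By Theorem \ref{gluing} again, it extends to an $X$-automorphism $h$ over $[Zv]$. Then $h^{-1}g$ extends $f$ and is the identity on $[Z']$.
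\end{proof}

\section{Saturation from categoricity}\label{sec-sat}

Until the end of Section \ref{sec-transfer}, we also assume:

\begin{hypothesis}
$K$ has arbitrarily large models and is categorical in $\mu > \lambda$.
\end{hypothesis}

The first two lemmas are standard uses of Ehrenfeucht--Mostowski models.

\begin{lem}[Stability]\label{stable}
If $\|N\| \ge \mu$ and $B \le N$ is small, then $N$ realizes at most $\lambda$ types of finite tuples over $B$.
\end{lem}
\begin{proof}
A counterexample would lie in a submodel of size $\mu$. So we may assume that $N = \EM(\mu)$ and $B \le \EM(J)$ with $J$ small. The type over $B$ of a tuple of terms is determined by the terms and by the order type of their arguments over $J$. Since $J$ is well-ordered, there are at most $\lambda$ possibilities.
\end{proof}

\begin{lem}\label{move}
Fix any blueprint and any linear order $I$. If $J \subseteq I$ is countable and $i, j \in I \setminus J$, then $i \equiv_{\EM(J)} j$. If $I$ is infinite, then it is symmetric over $\EM(\emptyset)$.
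\end{lem}
\begin{proof}
There is a linear order of size at most $\lambda$ with more than $\lambda$ cuts: order ${}^{<\theta}2$ lexicographically, where $\theta$ is least with $2^\theta > \lambda$. Replace each point by a copy of $\mathbb{Q}$ and add a copy of $\mathbb{Q}$ at each end. Call the result $I_0$. Fill $\lambda^+$ of the original cuts, and extend to an order of size $\mu$. By Lemma \ref{stable}, two of the points $x < y$ that fill these cuts have the same type over $\EM(I_0)$.

Now $I_0$ contains copies of $\mathbb{Q}$ below $x$, between $x$ and $y$, and above $y$. So if $i < j$, there is an order embedding that sends $J$ into $I_0$ and $i, j$ to $x, y$. This proves the first assertion. For the second, add a new point $k$ to $I$. Three uses of the first assertion give $ij \equiv kj \equiv ki \equiv ji$ over $\EM(J)$.
\end{proof}

\begin{notation}
Fix one blueprint. For a cardinal $\nu \ge \lambda$, let $E_\nu$ be the closure of $\EM(\emptyset) \cup \nu$ in $\EM(\nu)$.
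\end{notation}

The models $E_\nu$ form an increasing chain, and $\|E_\nu\| = \nu$. By categoricity, every model of size $\mu$ has the form $[X]$, where $X$ has size $\mu$ and is symmetric over a small model.

\begin{lem}\label{extract}
Let $N = [X]$, where $|X| \ge \mu$ and $X$ is symmetric over a small model. Let $B \le N$ be small and let $S \subseteq N$ have size $\lambda^+$. Then there is $C \subseteq N$ of size $\mu$ such that $|C \cap S| = \lambda^+$, $C$ is symmetric over $B$, and every permutation of $C$ extends to an automorphism of $N$ over $B$.
\end{lem}
\begin{proof}
For $c \in S$ choose a finite $v_c \subseteq X$ with $c \in [v_c]$. Shrinking $S$, we may assume that the $v_c$ form a $\Delta$-system. Choose a small infinite $Y \subseteq X$ which contains the root and satisfies $B \le [Y]$, and let $w_c$ enumerate $v_c \setminus Y$.

Shrink $S$ again, keeping its size, so that it is disjoint from $[Y]$ and all the tuples $w_c c$ have the same type over $[Y]$ (Lemma \ref{stable}). Discarding half of $S$ if necessary, we may assume that at least $\mu$ elements of $X$ lie outside $Y$ and all the $w_c$. Now $S$ consists of copies of one element on disjoint tuples. Add copies on $\mu$ further disjoint tuples and apply Corollary \ref{copies}.
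\end{proof}

The next theorem takes the place of amalgamation. Related statements about embeddings in a categoricity cardinal appear in \cite[Chapter IV]{She09} and \cite{OAI26a}. For universal classes and regular $\mu > \lambda^+$, it is in \cite{HK18}.

\begin{thm}\label{sat}
Let $B \le M \le N$, where $B$ is small and $\|M\| = \mu$. Every type of a finite tuple over $B$ that is realized in $N$ is realized in $M$.
\end{thm}
\begin{proof}
It suffices to consider $N \in K_\mu$. Say that $B$ is \emph{settled in $M$} if the conclusion holds for all $N \ge M$ in $K_\mu$. This property is invariant under isomorphisms. It passes to submodels of $B$ and to extensions of $M$ in $K_\mu$.

Any given $B$ is settled in some extension of $M$ in $K_\mu$. Otherwise we could build a chain of length $\lambda^+$ in $K_\mu$ that realizes a new type over $B$ at each step, and its union would contradict Lemma \ref{stable}.

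\underline{Claim.} Every $M \in K_\mu$ has an extension $N \in K_\mu$ in which all small submodels of $M$ are settled.

By categoricity, it is enough to find one such pair. Start with a model $\cl(AX)$, where $A$ is small and $|X| = \mu$, and pick distinct $x_\alpha \in X$ for $\alpha < \lambda^+$. A chain of length $\lambda^+$ gives an extension $N \in K_\mu$ in which $\cl(Ax_{<\alpha})$ is settled for every $\alpha < \lambda^+$. By categoricity, Lemma \ref{extract} applies to $N$, $A$ and $S := \{x_\alpha \mid \alpha < \lambda^+\}$. Let $C$ be the resulting set, and put $M := \cl(AC) \in K_\mu$.

A small submodel of $M$ lies in $\cl(AT)$ for some small $T \subseteq C$. Some permutation of $C$ sends $T$ into $C \cap S$. Hence some automorphism of $N$ sends $\cl(AT)$ into one of the models $\cl(Ax_{<\alpha})$. So $\cl(AT)$ is settled in $N$, which proves the claim.

Iterate the claim $\lambda^+$ times. The union of the chain has size $\mu$, and all its small submodels are settled in it. By categoricity, the same holds for every model of size $\mu$.
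\end{proof}

\section{Minimal types and bases}\label{sec-min}

Until Definition \ref{anchor-def}, we fix a small model $A$ and a set $X$ of size $\mu$ that is symmetric over $A$. We work inside $\M := [X]$.

\begin{lem}\label{outside}
Let $Z \subseteq Z' \subseteq X$ be infinite and small, let $[Z] \le B \le [Z']$, and let $c \notin B$. Then there are a finite $w \subseteq X \setminus Z'$ and $c' \in \cl(Bw) \setminus [Z']$ with $c' \equiv_B c$.
\end{lem}
\begin{proof}
By Theorem \ref{sat}, there is $c' \equiv_B c$ in $\cl(B \cup (X \setminus Z'))$. Since $c' \notin B$, Corollary \ref{meet} gives $c' \notin [Z']$.
\end{proof}

\begin{defin}
Let $Z \subseteq X$ be countably infinite, and let $p$ be the type over $[Z]$ of an element of $\M \setminus [Z]$. We call $p$ \emph{minimal} if, for every small $B$ with $[Z] \le B \le \M$, all realizations of $p$ in $\M \setminus B$ have the same type over $B$.
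\end{defin}

\begin{thm}\label{minimal}
For every countably infinite $Z \subseteq X$ there is a minimal type over $[Z]$.
\end{thm}
\begin{proof}
We first show that it suffices to check minimality for $B = [Z']$ with $Z' \supseteq Z$ countable. Let $B$ be any small model containing $[Z]$, and let $c, d \notin B$ realize $p$. Choose a small $Z'' \supseteq Z$ with $B \le [Z'']$. By Lemma \ref{outside} we may assume that $c, d \notin [Z'']$. Choose a countable $Z'$ with $Z \subseteq Z' \subseteq Z''$ and $c, d \in [Z' \cup (X \setminus Z'')]$. If $c \equiv_{[Z']} d$, then $c \equiv_{[Z'']} d$ by Corollary \ref{stationary}, and so $c \equiv_B d$.

Suppose now that the theorem fails. By Corollary \ref{perm}, it fails for every $Z$. Partition $X$ into sets $U$, $V$, $W$ of size $\mu$. We choose countably infinite sets $Z_0 \subseteq Z_1 \subseteq \cdots \subseteq U$ and elements $b_n \in [Z_nV] \setminus [Z_n]$ with
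$$
b_{n+1} \equiv_{[Z_n]} b_n \qquad \text{and} \qquad b_{n+1} \not\equiv_{[Z_{n+1}]} b_n.
$$
Take any $Z_0$ and any $b_0 \in V$. Given $Z_n$ and $b_n$, the type of $b_n$ over $[Z_n]$ is not minimal. So for some countable $Z_{n+1} \supseteq Z_n$, it has two realizations outside $[Z_{n+1}]$ with different types over $[Z_{n+1}]$. After applying an automorphism over $[Z_n]$ given by Corollary \ref{perm}, we may assume that $Z_{n+1} \subseteq U$ and that both realizations lie in $[Z_{n+1}V]$. One of them can serve as $b_{n+1}$.

By Corollary \ref{stationary}, $b_{n+1} \equiv_{[Z_nW]} b_n$. Thus there are embeddings
$$
\cl([Z_nW]b_n) \to \cl([Z_{n+1}W]b_{n+1})
$$
over $[Z_nW]$ that send $b_n$ to $b_{n+1}$. Let $Z_\omega := \bigcup_n Z_n$. The direct limit is an extension of $[Z_\omega W]$ containing an element $b$ with $b \equiv_{[Z_n]} b_n$ for all $n$. By Theorem \ref{sat}, applied over $[Z_\omega]$, there is such a $b$ in $[Z_\omega W]$ itself.

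Choose $n$ with $b \in [Z_nW]$. Then $b$ and $b_n$ lie in $[Z_nVW]$, and $VW$ is disjoint from $Z_{n+1}$. Corollary \ref{stationary} gives $b \equiv_{[Z_{n+1}]} b_n$. But also $b \equiv_{[Z_{n+1}]} b_{n+1}$, a contradiction.
\end{proof}

Fix a countably infinite $Z \subseteq X$, and choose $Z_0 \subseteq Z$ such that $Z_0$ and $Z \setminus Z_0$ are both infinite. Fix a minimal type $p$ over $[Z_0]$, and let $D$ be its set of realizations in $\M$. By Lemma \ref{outside}:
\begin{equation}\tag{$*$}
\text{for each small } Z' \supseteq Z_0, \ D \text{ meets } [Z_0 \cup (X \setminus Z')] \setminus [Z'].
\end{equation}

\begin{lem}[No Vaughtian pairs]\label{novp}
Let $B$ be small with $[Z] \le B \le \M$, and let $c \notin B$. Then $D$ meets $\cl(Bc) \setminus B$.
\end{lem}
\begin{proof}
Choose a small $Z' \supseteq Z$ with $B \le [Z']$. The conclusion depends only on the type of $c$ over $B$. So by Lemma \ref{outside}, we may assume that $c \in \cl(Bw) \setminus [Z']$ for a finite tuple $w$ from $X \setminus Z'$. For $\alpha < \mu$, take copies $c_\alpha$ of $c$ over $Z'$ on pairwise disjoint tuples $w_\alpha$. Then $c_\alpha \in \cl(Bw_\alpha)$, and $\cl(B \cup \{c_\alpha \mid \alpha < \mu\})$ has size $\mu$ by Corollary \ref{copies}. By $(*)$ and Theorem \ref{sat}, this model contains some $d \in D \setminus B$.

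After renumbering, there is $k < \omega$ with $d \in \cl(Bc_{\le k}) \setminus \cl(Bc_{<k})$. Corollary \ref{meet}, applied to $\cl(Bc_{<k}) \le [Z'w_{<k}]$ and $w_k$, shows that $d \notin [Z'w_{<k}]$.

Choose a finite $B_0 \subseteq B$ with $d \in \cl(AB_0w_{<k}c_k)$ and $c_k \in \cl(AB_0w_k)$. Choose a finite $u \subseteq Z'$ with $B_0 \subseteq [u]$. Take a permutation of $X$ that exchanges $w_{<k}$ with a tuple from $Z \setminus (Z_0 \cup u)$ and moves nothing else. Extend it to an automorphism $\pi$ of $\M$ over $[Z_0uw_k]$.

Then $\pi$ fixes $[Z_0]$, $B_0$ and $c_k$ pointwise, so $\pi(d) \in D \cap \cl(Bc_k)$. It maps $[Z'w_{<k}]$ onto itself, so $\pi(d) \notin B$. Since $c_k \equiv_B c$, we are done.
\end{proof}

Call a well-ordered sequence of realizations of $p$ \emph{independent} if no term lies in the closure of $[Z]$ and the earlier terms.

\begin{lem}\label{indep}
Let $b_0, \ldots, b_n$ and $c_0, \ldots, c_n$ be independent sequences from $D$. Every isomorphism $f$ witnessing $b_{<n} \equiv_{[Z]} c_{<n}$ extends to one witnessing $b_{\le n} \equiv_{[Z]} c_{\le n}$.
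\end{lem}
\begin{proof}
Choose a finite $v \subseteq X \setminus Z$ with $b_{<n}, c_{<n}$ in $[Zv]$. By $(*)$ there is $d \in D \cap [X \setminus v]$ outside $[Zv]$. By Corollary \ref{stationary}, $f$ extends to an isomorphism over $[X \setminus v]$, and this extension fixes $d$. By minimality, $b_n \equiv d$ over $\cl([Z]b_{<n})$ and $d \equiv c_n$ over $\cl([Z]c_{<n})$. Compose the three maps.
\end{proof}

We now carry this structure over to models that are not assumed to embed into $\M$.

\begin{defin}\label{anchor-def}
Let $A \le N$ be small, let $Z \subseteq N$ be countably infinite, and let $\bb$ be a finite tuple from $N$.
\begin{enumerate}
\item $(A, Z, \bb)$ is \emph{stretchable} if, in some extension of $\cl^N(AZ\bb)$, there is a set $X \supseteq Z$ of size $\mu$ that is symmetric over $A$.
\item $(A, Z)$ is an \emph{anchor} of $N$ if $(A, Z, \bb)$ is stretchable for every finite tuple $\bb$ from $N$.
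\end{enumerate}
\end{defin}

Stretchability depends only on the isomorphism type of the small model $\cl^N(AZ\bb)$ with $A$, $Z$ and $\bb$ distinguished.

\begin{thm}\label{basis}
Let $M \le N_1, N_2$, where $N_1$ and $N_2$ have size greater than $\lambda$. Let $A \le M$ and $Z \subseteq M$ be such that $(A, Z)$ is an anchor of both $N_1$ and $N_2$, and put $M_0 := \cl(AZ)$. Then there are $Y \subseteq M$ and $Y \subseteq Y_\ell \subseteq N_\ell$, for $\ell = 1, 2$, such that:
\begin{enumerate}
\item $M = \cl(M_0Y)$ and $N_\ell = \cl(M_0Y_\ell)$.
\item $Y_1$ and $Y_2$ are similar symmetric sets over $M_0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $X$ witness stretchability for the empty tuple, and define $\M$, $Z_0$, $p$ and $D$ as above. Thus $M_0 = [Z]$.

The type over $M_0$ of every finite tuple $\bb$ from $N_\ell$ is realized in $\M$. Indeed, let $X'$ witness that $(A, Z, \bb)$ is stretchable. By Theorem \ref{sat}, the type is realized in $\cl(AX')$. The sets $X$ and $X'$ are similar because both contain $Z$. So $\cl(AX') \cong \M$ over $M_0$ by Theorem \ref{gluing}.

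Let $c \in N_\ell$. Then $\cl(M_0c)$ is isomorphic over $M_0$ to a small $B' \le \M$. Lemma \ref{novp}, applied to $B := \cl(M_0 \cup (D \cap B'))$, shows that $B = B'$. Hence each of $M$, $N_1$, $N_2$ is the closure of $M_0$ and of its own realizations of $p$. Choose an independent sequence in $M$ that cannot be continued in $M$, and then continue it in $N_\ell$ for as long as possible. The ranges $Y$ and $Y_\ell$ of these sequences satisfy (1). In particular, $Y_\ell$ is infinite.

By $(*)$ and Corollary \ref{copies}, $D$ contains a set $\{d_n \mid n < \omega\}$ which is symmetric over $M_0$ and is independent in every order. The second paragraph shows that Lemma \ref{indep} remains true when $b_0, \ldots, b_n$ are taken from $N_\ell$. So every independent sequence of length $n$ in $N_\ell$ has the type of $d_{<n}$ over $M_0$, and therefore stays independent when reordered. It follows that every injective $\omega$-sequence from $Y_\ell$ is independent. Taking the union of a chain of isomorphisms given by Lemma \ref{indep}, we see that it has the type of $\seq{d_n : n < \omega}$ over $M_0$. This proves (2).
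\end{proof}

\begin{cor}\label{anchor-iso}
If $N$ has an anchor and $\|N\| = \nu > \lambda$, then $N \cong E_\nu$.
\end{cor}
\begin{proof}
Let $(A, Z)$ be an anchor, and let $X$ witness stretchability for the empty tuple. By categoricity, $\cl(AX) \cong E_\mu$. By Corollary \ref{perm}, we may choose the isomorphism so that it sends $\cl(AZ)$ into $E_\lambda$. After renaming, $\cl(AZ) \le E_\lambda$ and $X \subseteq E_\mu$.

Every finite tuple from $E_\nu$ has the same type over $E_\lambda$ as a tuple from $E_\mu$, again by Corollary \ref{perm}. So $(A, Z)$ is also an anchor of $E_\nu$. Apply Theorem \ref{basis} to $N$ and $E_\nu$, with $M := \cl(AZ)$. Both $Y_1$ and $Y_2$ have size $\nu$, so $N \cong E_\nu$ by Theorem \ref{gluing}.
\end{proof}

\section{Categoricity transfer at the Hanf number}\label{sec-transfer}

It remains to find anchors. A model of size $H_1$ is not yet known to contain any symmetric set. We look for one inside an end-homogeneous sequence, built as in the proof of the Erd\H{o}s--Rado theorem.

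\begin{lem}\label{endhom}
Let $\kappa \ge \lambda$, let $\|N\| > 2^\kappa$, and let $A \le N$ be small. There are distinct $y_\alpha \in N \setminus A$, for $\alpha < \kappa^+$, such that $y_\alpha \equiv y_\gamma$ over $\cl(Ay_{<\alpha})$ whenever $\alpha < \gamma$.
\end{lem}
\begin{proof}
There are at most $2^\kappa$ types of elements over a model of size at most $\kappa$. So a chain of length $\kappa^+$ yields $M$ of size $2^\kappa$, with $A \le M \le N$, which realizes every such type over a submodel of $M$ that is realized in $N$. Fix $y \in N \setminus M$, and choose $y_\alpha \in M$ with $y_\alpha \equiv y$ over $\cl(Ay_{<\alpha})$.
\end{proof}

\begin{lem}\label{block}
Fix any blueprint. Let $I$ consist of $\mu$ followed by two further points $i < k$. Let $A \le \EM(\emptyset)$, and let $z_n \in \EM(\{i\})$ for $n < \omega$. Suppose that $z_n \equiv k$ over $\cl(AJz_{<n})$ for all $n$ and all countable $J \subseteq \mu$. Then $\mu \cup \{z_n \mid n < \omega\}$ is symmetric over $A$ in $\EM(I)$.
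\end{lem}
\begin{proof}
We show by induction on $n$ that $z_{<n} \equiv j_{<n}$ over $\cl(AJ)$, for all countable $J \subseteq \mu$ and all distinct $j_0, j_1, \ldots \in \mu \setminus J$. The model $\cl(AJz_{<n})$ lies in $\EM(Ji)$. So $z_n \equiv k \equiv j_n$ over this model, by the assumption and Lemma \ref{move}. Hence
$$
z_{<n}z_n \equiv z_{<n}j_n \equiv j_{<n}j_n \quad \text{over } \cl(AJ),
$$
where the second step is the induction hypothesis for $Jj_n$.

Now fix a countably infinite $J$ and such a sequence $j_0, j_1, \ldots$. By Lemma \ref{move}, $\mu$ is symmetric over $A$. So each $Jz_{<n}$ is symmetric over $A$ and similar to $\mu$. Theorem \ref{gluing} gives an increasing chain of isomorphisms $\cl(AJj_{<n}) \cong \cl(AJz_{<n})$ over $\cl(AJ)$ that send $j_m$ to $z_m$. Its union shows that $J \cup \{z_n \mid n < \omega\}$ is symmetric over $A$. As $J$ was arbitrary, the lemma follows.
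\end{proof}

\begin{thm}\label{anchor-exists}
There is $\chi < H_1$ such that every model of size at least $\min(\mu, \chi)$ has an anchor.
\end{thm}
\begin{proof}
A model of size at least $\mu$ has a submodel isomorphic to $E_\mu$. So it contains a set $X$ of size $\mu$ that is symmetric over a small $A$. Then $(A, Z)$ is an anchor for every countably infinite $Z \subseteq X$.

Suppose that no $\chi < H_1$ works. Fix $\beta < (2^\lambda)^+$ and let $\kappa := \beth_\beta + \lambda$. Choose a model $N_\beta$ of size greater than $2^\kappa$ that has no anchor. Skolemize it, and let $A_\beta$ be the substructure generated by the empty set. Let $\seq{y_\alpha : \alpha < \kappa^+}$ be given by Lemma \ref{endhom} over $A_\beta$. For each limit $\alpha$, choose a finite tuple $\bb_\alpha$ such that
$$
(A_\beta, \{y_{\alpha + n} \mid n < \omega\}, \bb_\alpha) \text{ is not stretchable.}
$$
For some $m$, the set $P_\beta$ of those $y_\alpha$ with $\alpha$ limit and $\bb_\alpha$ of length $m$ has size $\kappa^+$. We order $P_\beta$ by the indices. One value of $m$ occurs for cofinally many $\beta$, so we may assume that $m$ does not depend on $\beta$.

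Expand $N_\beta$ further by:
\begin{itemize}
\item a unary function $s$ with $s(y_\alpha) = y_{\alpha+1}$;
\item an $m$-tuple $\bb$ of unary functions with $\bb(y_\alpha) = \bb_\alpha$ for $y_\alpha \in P_\beta$;
\item a ternary function $F$ such that, for $\alpha < \gamma$, the map $F(y_\alpha, y_\gamma, \cdot)$ restricts to an isomorphism witnessing $y_\alpha \equiv y_\gamma$ over $\cl(A_\beta y_{<\alpha})$.
\end{itemize}
In all other cases, let these functions return their first argument. Then $A_\beta$ is still the substructure generated by the empty set.

Take the blueprint given by Fact \ref{morley}, and let $I$, $i$, $k$ be as in Lemma \ref{block}. Put $A := \EM(\emptyset)$ and $z_n := s^n(i)$. For finite $J \subseteq \mu$, the structure $\EM(Jik)$ is isomorphic to a substructure of some $N_\beta$, whose reduct is a submodel. Under this isomorphism, $J$ and $z_{<n}$ precede $z_n$ in the sequence $\seq{y_\alpha}$, and $z_n$ precedes $k$. Therefore $F(z_n, k, \cdot)$ restricts to an isomorphism witnessing $z_n \equiv k$ over $\cl(AJz_{<n})$. Since the same function works for all finite $J$, it works for all $J \subseteq \mu$.

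By Lemma \ref{block}, $(A, \{z_n \mid n < \omega\}, \bb(i))$ is stretchable. But $\EM(\{i\})$ is isomorphic to a substructure of some $N_\beta$, with $i$ sent into $P_\beta$. This contradicts the choice of the tuples $\bb_\alpha$.
\end{proof}

We can now prove Theorem \ref{thm-inter}, in a slightly stronger form.

\begin{thm}\label{main}
There is a cardinal $\chi$ with $\lambda < \chi < H_1$ and $\chi \le \mu$ such that:
\begin{enumerate}
\item For $\nu > \lambda$, $K$ is categorical in $\nu$ if and only if $\nu \ge \chi$.
\item $K_{\ge \chi}$ has amalgamation, joint embedding and no maximal models.
\item The type of a finite tuple over a model $M \in K_{\ge \chi}$ is determined by its restrictions to the small submodels of $M$. In particular, $K$ is $\chi$-tame.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\chi$ be the least categoricity cardinal above $\lambda$. We may assume that $\mu = \chi$. Theorem \ref{anchor-exists} and Corollary \ref{anchor-iso} give (1), and show that $\chi < H_1$. Since the $E_\nu$ form a strictly increasing chain, $K_{\ge \chi}$ has joint embedding and no maximal models.

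Let $M \le N_1, N_2$ be in $K_{\ge \chi}$. Extending $N_1$ and $N_2$, we may assume that both are isomorphic to $E_\nu$ for some $\nu > \|M\|$. Choose a small $A \le M$ and a set $S \subseteq M$ of size $\lambda^+$. Apply Lemma \ref{extract} over $A$, first to $S$ in $N_1$ to get $C_1$, and then to $S \cap C_1$ in $N_2$ to get $C_2$. For a countably infinite $Z \subseteq S \cap C_1 \cap C_2$, the pair $(A, Z)$ is an anchor of both $N_1$ and $N_2$.

Take $M_0$, $Y$, $Y_1$, $Y_2$ from Theorem \ref{basis}. Then $Y$ is infinite and $|Y_1 \setminus Y| = |Y_2 \setminus Y| = \nu$. By Theorem \ref{gluing}, the identity of $M$ extends to an isomorphism $N_1 \cong N_2$. This completes (2).

By the same argument, any two types of finite tuples over $M$ are realized in one such $N_1$, say by $\bb$ and $\bb'$. Choose a countably infinite $Y_0 \subseteq Y$ with $\bb, \bb'$ in $\cl(M_0 \cup Y_0 \cup (Y_1 \setminus Y))$. If the two types agree over the small model $\cl(M_0Y_0)$, then they are equal by Corollary \ref{stationary}. This proves (3).
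\end{proof}

The first assertion of Theorem \ref{thm-univ} is a special case of Theorem \ref{main}. The second is a special case of the next result.

\begin{thm}\label{countable}
Suppose that $K$ is the class of models of an $L_{\omega_1,\omega}$ sentence in a countable vocabulary, ordered either by inclusion or by elementarity for a countable fragment. Suppose that $K$ admits intersections. Then $\chi < \beth_{\omega_1}$ in Theorem \ref{main}.
\end{thm}
\begin{proof}
Here $\lambda = \aleph_0$. It suffices to prove Theorem \ref{anchor-exists} with $\beth_{\omega_1}$ in place of $H_1$. We consider only anchors whose first component is $\cl(\emptyset)$. A \emph{marked model} is a triple $(B, \bar{z}, \bb)$, where $B \in K$ is countable, $\bar{z}$ is an injective $\omega$-sequence from $B$, and $\bb$ is a finite tuple from $B$. Call it stretchable if $(\cl(\emptyset), \{z_n \mid n < \omega\}, \bb)$ is.

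\underline{Claim 1.} Up to isomorphism, only countably many stretchable marked models satisfy $B = \cl(\bar{z}\bb)$.

Let $X'$ witness stretchability. We may assume that $\cl(X') = E_\mu$ and, by Theorem \ref{sat}, that $\bb$ lies in $E_\mu$. Write $E_\mu = [\mu]$, where the base is $\EM(\emptyset)$. By the proof of Lemma \ref{extract}, $X'$ contains infinitely many copies, on disjoint tuples, of one element $c \in [Yw]$ over a countably infinite $Y \subseteq \mu$. By Corollary \ref{perm}, we may assume that $Y = \omega$.

By Lemma \ref{stable}, there are countably many possibilities for the type of $wc$ over $[\omega]$. By Theorem \ref{gluing}, this type determines the type of an $\omega$-sequence of such copies. By Lemma \ref{countable-perm}, it therefore determines $(\cl(\bar{z}), \bar{z})$ up to isomorphism. By Theorem \ref{gluing} again, it determines $(\cl(X'), \bar{z})$ up to isomorphism. Lemma \ref{stable} then leaves countably many possibilities for the type of $\bb$ over $\cl(\bar{z})$.

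\underline{Claim 2.} For each length of $\bb$, there is an $L_{\omega_1,\omega}$ sentence that holds in a marked model exactly when it is stretchable.

Consider the pairs formed by a marked model $(B, \bar{z}, \bb)$ with universe $\omega$ and a submodel $B' \le B$ such that $(B', \bar{z}, \bb)$ lies in one of the isomorphism classes of Claim 1. These classes have Scott sentences, so the pairs form a Borel set. The projection to the first coordinate is injective on this set, because $B'$ must be $\cl^B(\bar{z}\bb)$. Its image, the set of stretchable marked models, is therefore Borel by the Lusin--Souslin theorem \cite[15.1]{Kec95}. An isomorphism-invariant Borel set is $L_{\omega_1,\omega}$-definable by the L\'opez-Escobar theorem \cite[16.8]{Kec95}. This proves the claim.

Suppose now that there are models without anchors in cofinally many cardinals below $\beth_{\omega_1}$. For $\beta < \omega_1$, build $N_\beta$, $\seq{y_\alpha}$, $s$, $\bb$ and $F$ as in the proof of Theorem \ref{anchor-exists}, with $A_\beta := \cl(\emptyset)$. Add a predicate $P$ for $P_\beta$ and a relation $<$ for the order of the $y_\alpha$. Add relations that define $\cl(y_{<\alpha})$ and $\cl(y_{<\alpha}y_\gamma)$ uniformly in $y_\alpha \le y_\gamma$. Finally add unary functions $e_n$ such that, for $y \in P$, the $e_n(y)$ enumerate the closure of $\{s^n(y) \mid n < \omega\} \cup \bb(y)$.

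Being a submodel is expressible in $L_{\omega_1,\omega}$. So by Claim 2, a single sentence, true in every $N_\beta$, states that the reduct is in $K$ and that:
\begin{itemize}
\item $<$ linearly orders a set which contains $P$ and is closed under $s$, and $y < s(y)$ on this set. If $y < y'$ are in $P$, then $s^n(y) < y'$ for all $n$.
\item For $y < y'$, the map $F(y, y', \cdot)$ is an isomorphism between the two submodels named for it. It sends $y$ to $y'$, and it fixes pointwise a named submodel containing all predecessors of $y$.
\item For $y \in P$, the $e_n(y)$ enumerate a submodel which, together with $\seq{s^n(y) : n < \omega}$ and $\bb(y)$, is a marked model that is not stretchable.
\end{itemize}
This sentence has models with $|P| \ge \beth_\beta$ for every $\beta < \omega_1$. Add Skolem functions for a countable fragment that contains it and the fragment defining $\le$, if there is one. By Morley's theorem for $L_{\omega_1,\omega}$ (\cite{Mor65b}; see also \cite{Kei71}), there is a blueprint whose models satisfy the sentence, with the generators forming a $<$-increasing sequence in $P$. The first two clauses give the assumption of Lemma \ref{block} for $A := \cl(\emptyset)$ and $z_n := s^n(i)$. Its conclusion contradicts the third clause.
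\end{proof}

Intersections enter the proof through the fact that an $S$-automorphism preserves every $[T]$ with $T \subseteq S$. Prime models are not canonical as subsets, so they do not provide this. By \cite{OAI26b}, some hypothesis is needed in Theorem \ref{thm-inter}, and one can ask:

\begin{question}
Does Conjecture \ref{conj}(\ref{conj-2}) hold in ZFC for AECs with primes over sets of the form $M \cup \{a\}$? Does it hold in ZFC for AECs with amalgamation?
\end{question}

\appendix

\section{The thresholds are optimal}\label{sec-app}

The following example is the usual coding of the cumulative hierarchy. A version of it appears in the introduction of \cite{HK18}.

\begin{example}
Let $\lambda$ be infinite and let $\alpha < (2^\lambda)^+$. Fix distinct sets $S_\gamma \subseteq \lambda$ for $\gamma < \omega + \alpha$. The vocabulary has unary predicates $Q$ and $P_\xi$ for $\xi < \lambda$, a binary relation $R$, and a binary function $F$. Let $K^\alpha$ consist of the structures of the following two kinds.
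\begin{enumerate}
\item All relations are empty, and $F(x,y) = x$.
\item $Q$ holds everywhere. For each $x$, the set $\{\xi \mid P_\xi(x)\}$ equals some $S_\gamma$, and we call $\gamma$ the rank of $x$. If $xRy$, then $x$ has smaller rank than $y$. If $x \neq y$, then exactly one of $F(x,y)Rx$ and $F(x,y)Ry$ holds.
\end{enumerate}
This is a universal class with $\LS(K^\alpha) = \lambda$. In a structure of the second kind, $R$ is well-founded and extensional, and the Mostowski collapse is contained in $V_{\omega + \alpha}$. Conversely, $(V_{\omega+\alpha}, \in)$ expands to such a structure. So for $\nu > \lambda$, the class $K^\alpha$ is categorical in $\nu$ if and only if $\nu > \beth_\alpha$.

Thus $H_1$ cannot be lowered in Theorems \ref{thm-univ} and \ref{thm-inter}, for any value of $\LS(K)$. When $\lambda = \aleph_0$ and $\alpha < \omega_1$, the class is defined by a universal $L_{\omega_1,\omega}$ sentence. So $\beth_{\omega_1}$ cannot be lowered either.
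\end{example}

\begin{remark}
The Hart--Shelah examples \cite{HS90, BK09} have arbitrarily large models, and their categoricity stops at some $\aleph_n$. In \cite[Section 2]{Vas17a} they are listed among the classes that admit intersections, which would contradict Theorem \ref{thm-inter}. However, they do not admit intersections, even locally.

In these structures, each $k$-element subset $u$ of an index set $I$ carries a torsor under the group of finitely supported functions $[I]^k \to \mathbb{Z}/2\mathbb{Z}$. A submodel with index set $I_1 \subsetneq I$ contains, for each $u \subseteq I_1$, a single orbit of the corresponding smaller group. Let $M$ be a smaller submodel, with index set $I_0 \subsetneq I_1$, and take $u \not\subseteq I_0$. Replacing the orbit over $u$ by another one gives a second submodel with index set $I_1$ that contains $M$. The intersection of the two has an empty fiber over $u$. So the closure of $M \cup I_1$ is not a model.
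\end{remark}

\end{document}
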